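\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mD}{\mathbf{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\gr}{\nabla_{x,z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{On the shallow water limit\\ of the Euler and Navier--Stokes equations\\ in the presence of a shoreline}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
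We consider a layer of incompressible fluid, with depth of order $\e$, over an uneven bottom which may be partly dry. Above it lies vacuum or a light fluid of density $\rho_-$. We prove an energy estimate, uniform in $\e$, $\rho_-$ and the viscosity, which compares every finite energy flow with every smooth solution of the Saint-Venant or Green--Naghdi equations. It requires no lower bound on the depth and no condition on the shape of the shoreline. For well-prepared data and sufficiently small $\rho_-$ and viscosity, the two models are thereby justified up to the shoreline, with mean square errors $O(\e^2)$ and $O(\e^4)$ respectively. These are the orders known when the depth is bounded below.
\end{abstract}

\section{Introduction}

\subsection{Description of the problem}
We study a thin layer of water which is free to run up and down a beach. Let $x\in\T^n$, $n=1,2$, be the horizontal variable and $z$ the vertical one. Let $\e$ be the ratio of the typical depth to the typical wavelength. We measure lengths in wavelengths and velocities in units of the long wave speed, so that gravity equals $1/\e$. The motion takes place in the container
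\[
\Omega=\{(x,z):\ \e b(x)<z<1\},
\]
and $s:=z/\e-b(x)$ denotes the rescaled height above the bottom. The water has density $1$ and characteristic function $\chi$. The rest of $\Omega$ contains air of density $\rho_-\in[0,1/2]$, and we set $\rho=\chi+\rho_-(1-\chi)$. The velocity $v=(v',v_z)$ solves
\begin{equation}\tag{E}\label{E}
\left\{
\begin{array}{l}
\partial_t(\rho v)+\dv_{x,z}(\rho v\otimes v-2\nu\,\mathbb{S}v)+\gr\, p=-\e^{-1}\rho\, e_z,\\[3pt]
\partial_t\rho+\dv_{x,z}(\rho v)=0,\qquad \dv_{x,z}v=0,
\end{array}\right.
\end{equation}
where $\mathbb{S}v$ is the symmetric gradient and $\nu\ge0$ is the viscosity. With $N$ the unit normal to $\partial\Omega$, we impose the slip conditions
\begin{equation}\tag{BC}\label{BC}
v\cdot N=0,\qquad \nu\,(\mathbb{S}v\,N)_{\rm tan}=0\qquad\text{on }\partial\Omega .
\end{equation}
The case $\rho_-=\nu=0$, with $p=0$ outside the water, is the water wave problem.

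We are interested in the behaviour, as $\e\to0$, of the depth and the discharge
\[
H(t,x)=\int\chi\,ds,\qquad q(t,x)=\int\chi\,v'\,ds .
\]
They are expected to be close to $h$ and $hu$, where $(h,u)$ solves the Saint-Venant equations
\begin{equation}\tag{SV}\label{SV}
\partial_th+\dv(hu)=0,\qquad \mD u+\nabla(h+b)=0\qquad\text{in }\{h>0\},
\end{equation}
with $\mD=\partial_t+u\cdot\nabla$. A more accurate description is expected from the Green--Naghdi equations
\begin{equation}\tag{GN}\label{GN}
\partial_th+\dv(hu)=0,\qquad \mD u+\nabla(h+b)+\e^2\N=0\qquad\text{in }\{h>0\}.
\end{equation}
Here, with $\theta=\dv u$, $\gamma_0=\mD(u\cdot\nabla b)$ and $\gamma_1=\theta^2-\mD\theta$,
\begin{equation}\label{N}
\N=(\gamma_0+h\gamma_1)\nabla h+\big(\gamma_0+\tfrac12h\gamma_1\big)\nabla b+\tfrac12h\nabla\gamma_0+\tfrac13h^2\nabla\gamma_1 .
\end{equation}
Multiplication by $h$ gives the familiar form $h\N=\nabla(\frac12h^2\gamma_0+\frac13h^3\gamma_1)+(h\gamma_0+\frac12h^2\gamma_1)\nabla b$. The boundary of the wet set $\{h>0\}$ is the \emph{shoreline}.

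When the depth is bounded below, the validity of these models is well understood. Ovsjannikov \cite{Ov} and Kano and Nishida \cite{KN} justified \eqref{SV} for analytic data. For Sobolev data we refer to Li \cite{Li}, Iguchi \cite{Ig} and Alvarez-Samaniego and Lannes \cite{AL}. The last work gives the errors $O(\e^2)$ for \eqref{SV} and $O(\e^4)$ for \eqref{GN}; see also the book \cite{LaBook}. Vorticity was included by Castro and Lannes \cite{CL1,CL2}, viscosity by Bresch and Noble \cite{BN}, and a second fluid, with surface tension, by Lannes \cite{La}. These proofs construct regular solutions of the full problem on a time interval independent of $\e$, and all of them use the lower bound on the depth.

A main use of the models, however, is to compute run-up and flooding, where this bound fails. The models themselves have been studied in that regime. Explicit solutions of \eqref{SV} with a moving shoreline were found by Carrier and Greenspan \cite{CG} and Thacker \cite{Th}. Over a flat bottom, \eqref{SV} is the physical vacuum problem for a gas, solved in \cite{CS,JM}. Lannes and M\'etivier \cite{LM} proved local well-posedness of \eqref{SV} and \eqref{GN} with a shoreline for $n=1$. For the Euler equations with an emerging bottom, de Poyferr\'e \cite{dP} obtained a priori estimates, and Ming and Wang \cite{MW} proved local well-posedness in two dimensions with surface tension and small contact angles. Neither work treats the limit $\e\to0$. To our knowledge, whether \eqref{SV} or \eqref{GN} approximates the full equations in the presence of a shoreline has remained open, even for $n=1$ and potential flow.

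We show that they do, on any time interval on which the solution of the model is smooth. We do not construct regular solutions of \eqref{E}--\eqref{BC}. Instead, our estimate holds for all flows of finite energy. This class contains every classical solution, and it contains a global solution for all data.

The idea behind our energy is explained in \ref{secidea}. Section \ref{secEE} contains the definitions, the energy estimate and the resulting statement on convergence. The proofs are in section \ref{secproof}. The appendix deals with the existence of finite energy flows, with potential initial data, and with the sharpness of the rate for \eqref{SV}.

\subsection{The Rayleigh--Taylor energy}\label{secidea}
A related energy appears in the work of Pusateri \cite{Pu} on the limit of vanishing density ratio and surface tension for two fluids, which builds on that of Shatah and Zeng \cite{SZ}. There the interface is controlled, uniformly in the small parameters, by a Rayleigh--Taylor energy of the form
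\begin{equation}\label{RTsurf}
\tfrac12\int_{S_t}(-\nabla_Np^\star)\,|\xi|^2\,dS,
\end{equation}
where $\xi$ is a high derivative of the curvature of the interface $S_t$. The weight comes from the pressure $p^\star$ of the \emph{limit} problem, not from the true pressure. The light fluid enters with a small weight, and the errors it causes are absorbed under a condition relating $\rho_-$ to the other small parameter.

We use a similar energy at the lowest order of regularity, with the shallow water model as the limit problem. Its pressure is $P\approx h-s$, which always has the stable sign. We let $\xi$ be the normal displacement of the true surface from that of the model. For small $\xi$, \eqref{RTsurf} then agrees to leading order with
\begin{equation}\label{RTvol}
\int_\Omega|\chi-\bar\chi|\,|P|\,dx\,dz,\qquad \bar\chi=\mathbf 1_{\{s<h\}} .
\end{equation}
Unlike \eqref{RTsurf}, this expression is unaffected by the edge of the surface at the shoreline. We continue $P$ to a negative function in the air and over the dry land. Wherever this continuation fails to solve the equations, the square of the error is at most $C|P|$. Water which strays there is therefore controlled by \eqref{RTvol}. The velocity of the model is continued smoothly into the air. This removes the Kelvin--Helmholtz term, at the price of an error of order $\rho_-$, to be compared with the mass of the water, which is of order $\e$.

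Comparing weak and smooth solutions through a relative energy goes back to Dafermos \cite{Da} and DiPerna \cite{Di}. Brenier \cite{Br} used it for the hydrostatic limit between rigid walls, and defect measures were included in \cite{BDS}. A volume error weighted by the distance to an interface appears in Fischer and Hensel \cite{FH}. The closest relative of our energy is the functional of Ifrim, Pineau, Tataru and Taylor \cite{IPTT}, which measures the distance between two regular free boundary Euler flows through their velocities and pressures. The quadratic correction of the velocity used below is classical; for rotational flows see \cite{CL2}.

\section{Theorems on the energy estimate}\label{secEE}

Let $\V$ be the space of divergence-free fields in $C^1(\overline\Omega)$ which are tangent to $\partial\Omega$.

\begin{defin}\label{defflow}
A \emph{finite energy flow} on $[0,T]$ consists of
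\begin{itemize}
\item a measurable $\chi$ with values in $[0,1]$, and a field $v$ with $\rho|v|^2\in L^\infty_tL^1_{x,z}$;
\item a viscous stress $\tau\in L^2((0,T)\times\Omega)$, with $\tau=0$ if $\nu=0$;
\item a bounded measurable $e(t)\ge0$, and a weakly measurable family of matrix-valued measures $\Sigma_t$ on $\overline\Omega$ with total variation at most $2e(t)$.
\end{itemize}
The values at $t=0$ are given by data $(\chi_0,v_0,e_0)$ of finite energy. For all $t$ outside a null set we require
\begin{align}
\Big[\int_\Omega\rho\varphi\Big]_0^t&=\int_0^t\!\!\int_\Omega\rho\,(\partial_t\varphi+v\cdot\gr\varphi),\label{mass}\\
\Big[\int_\Omega\rho v\cdot w\Big]_0^t&=\int_0^t\!\!\int_\Omega\Big(\rho v\cdot\partial_tw+(\rho v\otimes v-\tau):\gr w-\frac{\rho w_z}{\e}\Big)+\int_0^t\!\!\int_{\overline\Omega}\gr w:d\Sigma\label{mom}
\end{align}
for all $\varphi,w\in C^1([0,T]\times\overline\Omega)$ with $w(t)\in\V$, and
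\begin{equation}\label{ener}
\Big[\int_\Omega\rho\Big(\frac{|v|^2}2+\frac z\e\Big)+e\Big]_0^t+\frac1{2\nu}\int_0^t\!\!\int_\Omega|\tau|^2\le0 .
\end{equation}
The last term is omitted if $\nu=0$.
\end{defin}

The definition is deliberately wide, since our estimate holds for every member of the class. Classical water waves, with or without vorticity and shoreline, satisfy it with $\Sigma=0$, $e=0$, by integration by parts. So do weak solutions of \eqref{E}--\eqref{BC} obeying the energy inequality, with $\tau=2\nu\mathbb Sv$. The two fluids may also have different viscosities, both at most $\nu$. The pair $(\Sigma,e)$ leaves room for a Reynolds stress, or for a capillary stress together with its surface energy.

We next describe the solutions of the models. Fix $M\ge1$ and $T>0$, and assume $|b|_{C^7}\le M$.

\begin{defin}\label{defprofile}
A \emph{profile} is a pair $(h,u)$ with $|(h,u)|_{C^6([0,T]\times\T^n)}\le M$, such that $h(0,\cdot)$ is positive somewhere and
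\begin{equation}\label{cont}
\partial_th+\dv(hu)=0\qquad\text{on }[0,T]\times\T^n .
\end{equation}
Its \emph{defect} is
\[
r=\sup_{\{h>0\}}\big|\mD u+\nabla(h+b)+\e^2\N\big| .
\]
\end{defin}

The function $h$ may change sign. We write $h=h_+-h_-$; the depth of the model is $h_+$. Solutions of \eqref{GN} have $r=0$, and solutions of \eqref{SV} have $r\le C\e^2$. Asking for \eqref{cont} on the dry set costs at most one derivative. Indeed, if \eqref{cont} is known only in $\{h>0\}$, replace $h$ by the solution of this linear equation with the same initial value. Integration along the trajectories of $u$ shows that $h_+$ does not change.

Let $\Phi_t$ be the flow of $u$. It preserves the sign of $h$. We set
\begin{equation}\label{dist}
d(t,x)=\dist\big(\Phi_t^{-1}(x),\{h(0,\cdot)>0\}\big),
\end{equation}
which is comparable to the distance from $x$ to the wet set at time $t$. Given fields $\alpha_0,\beta_0$ with $C^3(\T^n)$ norms at most $M$, which describe the initial vertical shear, let $\alpha,\beta$ solve the linear transport equations
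\begin{equation}\label{ab}
\mD\alpha+\alpha\cdot\nabla u-\theta\alpha=\nabla\gamma_0-\gamma_1\nabla b,\qquad
\mD\beta+\beta\cdot\nabla u-2\theta\beta=\tfrac12\nabla\gamma_1
\end{equation}
with these initial values. For functions of $(t,x,s)$, the symbols $\nabla$ and $\dv$ denote horizontal derivatives at fixed $s$.

\begin{defin}\label{defenergy}
Introduce the following polynomials in $s$:
\begin{align*}
A&=su+\e^2A_1,& A_1&=\tfrac12s(s-h)\alpha+\tfrac13s(s^2-h^2)\beta,\\
V&=\partial_sA=u+\e^2V_1,& V_1&=(s-\tfrac12h)\alpha+(s^2-\tfrac13h^2)\beta,\\
W&=V\cdot\nabla b-\dv A,&\Gamma&=\cD W,
\end{align*}
where $\cD=\partial_t+V\cdot\nabla-(\dv A)\,\partial_s$. Fix a smooth function $\eta$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Regard $\Psi=\e\,\eta(\e s)A$ as a function of $(t,x,z)$. The comparison velocity and pressure are
\begin{equation}\label{UP}
U=(\partial_z\Psi,-\dv_x\Psi),\qquad P=\int_s^{h}\big(1+\e^2\Gamma(t,x,s')\big)\,ds'-d^2 .
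\end{equation}
With $\bar\chi=\mathbf 1_{\{s<h\}}$, the energy of a flow relative to the profile is $\E=\e^{-1}(E_K+E_{RT})$, where
\begin{equation}\label{Energy}
E_K=\frac12\int_\Omega\rho|v-U|^2+e,\qquad E_{RT}=(1-\rho_-)\int_\Omega|\chi-\bar\chi|\,|P| .
\end{equation}
\end{defin}

From now on $C$ and $\e_0$ denote positive constants which depend only on $M$ and $T$, and we assume $\e\le\e_0$. The energy controls the physical quantities as follows.

\begin{pro}\label{procoer}
For almost every time,
\begin{align}
\int_{\T^n}|H-h_+|^2\,dx+\int_{\T^n}H\,(h_-+d^2)\,dx&\le C\E,\label{c1}\\
\int_{\T^n}\frac{|q-h_+u|^2}{1+H}\,dx&\le C\E,\label{c2}\\
\int_{\T^n}\!\int\chi\,|v'-u|^2\,ds\,dx&\le C(\E+\e^4).\label{c3}
\end{align}
\end{pro}

\begin{teo}[Energy estimate]\label{teoEE}
Let $\e\le\e_0$, $0\le\rho_-\le1/2$ and $\nu\ge0$. For every profile and every finite energy flow on $[0,T]$,
\begin{equation}\label{EE}
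\E(t)\le C\Big(\E(0)+r^2+\e^8+\frac{\rho_-+\nu}{\e}\Big)\qquad\text{for almost every }t\in[0,T].
\end{equation}
\end{teo}

\begin{cor}[Justification up to the shoreline]\label{corconv}
Let $(h,u)$ be a profile which solves \eqref{SV} or \eqref{GN}. Put $j=1$ in the first case and $j=2$ in the second. Consider any finite energy flow with $\chi_0=\bar\chi(0)$ and $\int_\Omega(1-\chi_0)|v_0|^2\le M$, and set
\[
\lambda^2=\frac1\e\Big(\int_\Omega\chi_0|v_0-U(0)|^2+e_0+\rho_-+\nu\Big).
\]
Then, for almost every $t\in[0,T]$,
\begin{equation}\label{rate}
|H-h_+|_{L^2(\T^n)}+\Big|\frac{q-h_+u}{\sqrt{1+H}}\Big|_{L^2(\T^n)}+\Big(\int_{\T^n}H(h_-+d^2)\,dx\Big)^{1/2}\le C(\e^{2j}+\lambda).
\end{equation}
\end{cor}

We add some comments on these statements.

\begin{enumerate}
\item \emph{The shoreline.} The constants do not depend on the geometry of the dry set or on the rate at which $h$ vanishes. The third term in \eqref{rate} bounds the amount of water lying beyond the shoreline predicted by the model.

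\item \emph{Initial data.} For $j=1$ the condition $\lambda=O(\e^2)$ does not involve $\alpha_0,\beta_0$. It asks that $v_0=(u,\e(u\cdot\nabla b-s\theta))+O(\e^2)$ in mean square over the water, and that $e_0+\rho_-+\nu=O(\e^5)$. Potential flows are admissible at both orders, by lemma \ref{lempot}. The initial wind only has to be bounded in $L^2$.

\item \emph{The air.} Convergence only requires $\rho_-+\nu=o(\e)$, together with convergence of the data. The quotient $\rho_-/\e$ is of the order of the ratio between the masses of air and water. No surface tension is needed, although without it the inviscid two-fluid problem is ill-posed \cite{Eb}.

\item \emph{Existence.} By proposition \ref{proexist}, global finite energy flows exist for all data. For $\rho_-,\nu>0$ they can be taken to be weak solutions of \eqref{E}--\eqref{BC} with $\chi\in\{0,1\}$ and no defect measure. Profiles with $r=O(\e^2)$ and with $r=O(\e^4)$ exist for all analytic bottoms and data, whatever the shoreline; see \ref{secsharp}. There we also show that the rate $\e^2$ for \eqref{SV} cannot be improved.

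\item \emph{What is not claimed.} The bound on $(h,u)$ is a hypothesis, so the result stops when a bore forms. We do not show that a classical Euler flow stays classical up to time $T$; the estimate applies to it for as long as it does. The errors are measured in mean square, and the slip condition on the bottom is essential to the proof.
\end{enumerate}

\section{Proofs of the statements}\label{secproof}

\subsection{Preliminary estimates}
We write $\Pi_k$ for any polynomial in $s$ of degree at most $k$ whose coefficients are functions of $(t,x)$ bounded by $C$. Since $0<s\le C/\e$ in $\Omega$, the function $\e^k\Pi_k$ is bounded there. We use the two regions
\[
L=\Omega\cap\{s\le M+1\},\qquad G=\Omega\cap\{\e s\le1/4\}.
\]
For small $\e_0$ we have $\{\bar\chi=1\}\subset L\subset G$ and $|L|\le C\e$. Outside $L$ we have $s-h\ge1$.

The functions $\gamma_0,\gamma_1$ are bounded in $C^4$. Integrating \eqref{ab} along $\Phi_t$ shows that $\alpha,\beta$ are bounded in $C^3$. Hence the coefficients of $A$, $W$ and $\Gamma$ are bounded in $C^3$, $C^2$ and $C^1$ respectively. The function $d$ has Lipschitz norm at most $C$, and
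\begin{equation}\label{dprop}
\mD d=0\ \text{ a.e.},\qquad h\le0\ \text{ where }d>0,\qquad \dist(x,\{h(t,\cdot)>0\})\le Cd(t,x).
\end{equation}
The horizontal gradient at fixed $z$ is $\widetilde\nabla=\nabla-\nabla b\,\partial_s$, and $\partial_z=\e^{-1}\partial_s$. We set $\mD_U=\partial_t+U\cdot\gr$.

\begin{lem}[The comparison velocity]\label{lemU}
We have $U(t)\in\V$ and $|U|_{C^1([0,T]\times\overline\Omega)}\le C$. In $G$,
\begin{equation}\label{UG}
U=(V,\e W),\qquad \mD_U=\cD=\mD-s\theta\,\partial_s+\e^2\big(V_1\cdot\nabla-(\dv A_1)\,\partial_s\big).
\end{equation}
\end{lem}

\begin{proof}
In terms of $y=\e s=z-\e b(x)$,
\[
\Psi=\eta(y)\Big(yu+\tfrac12\e\,y(y-\e h)\alpha+\tfrac13y(y^2-\e^2h^2)\beta\Big).
\]
Thus $\Psi$ is bounded in $C^3$ as a function of $(t,x,z)$, and the bound on $U$ follows. By its form $U$ is divergence-free. It vanishes near $z=1$. On the bottom,
\[
U\cdot(-\e\nabla b,1)=-\dv_x\big[\Psi(t,x,\e b(x))\big]=0,
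\]
since $\Psi$ vanishes there. In $G$ we have $\Psi=\e A$. Hence $U'=\partial_sA=V$ and $U_z=-\e(\dv A-\nabla b\cdot\partial_sA)=\e W$. Finally $\mD_U=\partial_t+V\cdot\widetilde\nabla+W\partial_s=\cD$.
\end{proof}

We have $W=u\cdot\nabla b-s\theta+\e^2\Pi_3$ and $(\mD-s\theta\partial_s)(u\cdot\nabla b-s\theta)=\gamma_0+s\gamma_1$. Therefore
\begin{equation}\label{Gamma}
\Gamma=\gamma_0+s\gamma_1+\e^2\Pi_3+\e^4\Pi_5 .
\end{equation}
Put $Q=\e^2\int_s^h\Gamma\,ds'$ and $m=\int_0^1\Gamma(t,x,h+\kappa(s-h))\,d\kappa$. Then
\begin{equation}\label{Pforms}
P=h-s+Q-d^2=(h-s)(1+\e^2m)-d^2,
\end{equation}
and, with $p_1=\gamma_0(h-s)+\frac12\gamma_1(h^2-s^2)$,
\begin{equation}\label{Qm}
Q=\e^2p_1+\e^4\Pi_4+\e^6\Pi_6,\qquad m=\Pi_1+\e^2\Pi_3+\e^4\Pi_5 .
\end{equation}
All coefficients in \eqref{Gamma} and \eqref{Qm} are bounded in $C^1$. It follows that $Q$ is bounded in $C^1([0,T]\times\overline\Omega)$, and that in $\Omega$
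\begin{equation}\label{mbound}
|m|+|\cD m|\le C(1+s)\le C/\e .
\end{equation}

\begin{lem}[Estimates for the pressure]\label{lemP}
The function $P$ is Lipschitz, $\{P>0\}=\{\bar\chi=1\}$, and
\begin{gather}
\tfrac12\big(|h-s|+d^2\big)\le|P|\le2\big(|h-s|+d^2\big),\label{Psize}\\
|\mD_UP|\le C|P|\quad\text{a.e.}\label{DP}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{mbound}, $\e^2|m|\le1/2$ for small $\e_0$. Where $d>0$ we have $h\le0<s$, so the two terms in the last expression in \eqref{Pforms} are both negative. This gives the sign of $P$ and \eqref{Psize}.

Outside $G$ we have $|P|\ge1/(16\e)$, while $|\mD_UP|\le C/\e$ by \eqref{Pforms}. So it remains to prove \eqref{DP} in $G$. By \eqref{UG} and \eqref{cont},
\[
\cD(h-s)=-\theta(h-s)+\e^2\big(V_1\cdot\nabla h+\dv A_1\big).
\]
The last bracket is a cubic polynomial in $s$. Its value at $s=h$ is the divergence of $x\mapsto A_1(t,x,h(t,x))$, which is identically zero. The bracket thus has the form $(h-s)\Pi_2$, and $|\cD(h-s)|\le C|h-s|$. Together with \eqref{mbound}, this gives
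\[
\big|\cD\big((h-s)(1+\e^2m)\big)\big|\le C|h-s| .
\]
Finally, \eqref{dprop} gives $\cD d^2=2\e^2d\,V_1\cdot\nabla d$. Where $d>0$ we have $|h-s|=s+|h|$, so that $|V_1|\le C(1+s)|h-s|$. Hence $|\cD d^2|\le C|h-s|$.
\end{proof}

The next lemma measures how far $(U,P)$ is from solving the Euler equations. It is the only place where the momentum equation of the model is used.

\begin{lem}[The residual]\label{lemF}
Let $F=\mD_UU+\gr P+\e^{-1}e_z$. Then, almost everywhere,
\begin{equation}\label{Fest}
|F|\le C\quad\text{in }\Omega,\qquad |F|\le C(r+\e^4+d)\quad\text{in }L .
\end{equation}
\end{lem}

\begin{proof}
Since $-s=b-z/\e$, formula \eqref{Pforms} gives
\[
F=\mD_UU+\gr\big(h+b+Q-d^2\big),
\]
which is bounded. In $G$ the vertical component is $F_z=\e\cD W-\e\Gamma=0$, and the horizontal one is
\begin{equation}\label{Fh}
F'=\cD V+\nabla(h+b-d^2)+\widetilde\nabla Q .
\end{equation}
By \eqref{cont},
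\[
(\mD-s\theta\partial_s)(s-\tfrac12h)=-\theta(s-\tfrac12h),\qquad
(\mD-s\theta\partial_s)(s^2-\tfrac13h^2)=-2\theta(s^2-\tfrac13h^2).
\]
Using \eqref{UG} and then \eqref{ab}, we find
\begin{align*}
\cD V&=\mD u+\e^2\big((\mD-s\theta\partial_s)V_1+V_1\cdot\nabla u\big)+\e^4\Pi_4\\
&=\mD u+\e^2\Big((s-\tfrac12h)(\nabla\gamma_0-\gamma_1\nabla b)+\tfrac12(s^2-\tfrac13h^2)\nabla\gamma_1\Big)+\e^4\Pi_4 .
\end{align*}
On the other hand, by \eqref{N},
\begin{align*}
\widetilde\nabla p_1&=\nabla\big(\gamma_0h+\tfrac12\gamma_1h^2\big)-s\nabla\gamma_0-\tfrac12s^2\nabla\gamma_1+(\gamma_0+s\gamma_1)\nabla b\\
&=\N-(s-\tfrac12h)(\nabla\gamma_0-\gamma_1\nabla b)-\tfrac12(s^2-\tfrac13h^2)\nabla\gamma_1 .
\end{align*}
We insert both formulas and \eqref{Qm} in \eqref{Fh}. The terms of order $\e^2$ which depend on $s$ cancel, leaving
\[
F'=R-\nabla d^2+\e^4\Pi_4+\e^6\Pi_6,\qquad R:=\mD u+\nabla(h+b)+\e^2\N .
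\]
The field $R(t,\cdot)$ has Lipschitz norm at most $C$ and is bounded by $r$ on the wet set. By \eqref{dprop}, $|R|\le r+Cd$ everywhere. Since $s$ is bounded in $L$, the lemma follows.
\end{proof}

\subsection{Proof of proposition \ref{procoer}}
Recall that $dz=\e\,ds$, $\chi\le\rho$ and $1-\rho_-\ge1/2$.

\medskip\noindent
$\bullet$ \emph{Proof of \eqref{c1}.} Let $a(x)=\int|\chi-\bar\chi|\,ds$. Among functions $0\le f\le1$ on $\R$ with integral $a$, the quantity $\int f|s-h|\,ds$ is smallest for the characteristic function of an interval centred at $h$. Its value is then $a^2/4$. Hence \eqref{Psize} gives
\begin{equation}\label{abound}
\int_{\T^n}a^2\,dx\le C\E .
\end{equation}
As $\int\bar\chi\,ds=h_+$, we have $|H-h_+|\le a$, which bounds the first integral. The second one only involves points with $h\le0$. Above them $\bar\chi=0$ and $2|P|\ge h_-+d^2$.

\medskip\noindent
$\bullet$ \emph{Proof of \eqref{c2}.} Since $A_1$ vanishes at $s=0$ and $s=h$, we have $\int\bar\chi\,U'\,ds=h_+u$. Thus
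\[
q-h_+u=\int\chi\,(v'-U')\,ds+\int(\chi-\bar\chi)\,U'\,ds ,
\]
and the Cauchy--Schwarz inequality gives
\[
|q-h_+u|^2\le2H\int\chi|v-U|^2\,ds+Ca^2 .
\]
We divide by $1+H$, integrate in $x$ and use \eqref{abound}.

\medskip\noindent
$\bullet$ \emph{Proof of \eqref{c3}.} In $L$ we have $|U'-u|\le C\e^2$. Outside $L$ we have $\bar\chi=0$ and $|U'-u|^2\le C\le2C|P|$. The triangle inequality concludes the proof. \qed

\subsection{Proof of theorem \ref{teoEE}}

\subsubsection{Evolution of the energy}

\begin{pro}\label{proevol}
For almost every $t\in[0,T]$,
\begin{equation}\label{evol}
\big[E_K+E_{RT}\big]_0^t\le C\int_0^t(E_K+E_{RT}+\nu)\,dt'-\int_0^t\!\!\int_\Omega\rho\,(v-U)\cdot F .
\end{equation}
\end{pro}

\begin{proof}
$\bullet$ \emph{Evolution of $E_K$.} We split
\[
E_K=\Big(\int_\Omega\rho\Big(\frac{|v|^2}2+\frac z\e\Big)+e\Big)-\int_\Omega\rho v\cdot U+\int_\Omega\rho\Big(\frac{|U|^2}2-\frac z\e\Big).
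\]
To the three terms we apply \eqref{ener}, then \eqref{mom} with $w=U$, and then \eqref{mass} with $\varphi=|U|^2/2-z/\e$. The sum is
\begin{align*}
[E_K]_0^t\le&-\int_0^t\!\!\int_\Omega\rho\,(v-U)\cdot\Big(\partial_tU+v\cdot\gr U+\frac{e_z}\e\Big)\\
&+\int_0^t\!\!\int_\Omega\Big(\tau:\gr U-\frac{|\tau|^2}{2\nu}\Big)-\int_0^t\!\!\int_{\overline\Omega}\gr U:d\Sigma .
\end{align*}
The second integrand is at most $\frac\nu2|\gr U|^2$, and the third term is at most $C\int_0^te$. In the first term we write $\partial_tU+v\cdot\gr U=\mD_UU+(v-U)\cdot\gr U$. By lemma \ref{lemU},
\begin{equation}\label{evolK}
[E_K]_0^t\le C\int_0^t(E_K+\nu)\,dt'-\int_0^t\!\!\int_\Omega\rho\,(v-U)\cdot\Big(\mD_UU+\frac{e_z}\e\Big).
\end{equation}

\noindent
$\bullet$ \emph{Evolution of $E_{RT}$.} Let $\bar\rho=\bar\chi+\rho_-(1-\bar\chi)$. Since $0\le\chi\le1$ and $\bar\chi=\mathbf 1_{\{P>0\}}$,
\[
E_{RT}=\int_\Omega(\bar\rho-\rho)P .
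\]
The function $f=\bar\rho P=\rho_-P+(1-\rho_-)P_+$ is Lipschitz, with $\mD_Uf=\bar\rho\,\mD_UP$ almost everywhere. As $U(t)\in\V$, the integral of $U\cdot\gr f$ over $\Omega$ vanishes. Therefore
\[
\Big[\int_\Omega\bar\rho P\Big]_0^t=\int_0^t\!\!\int_\Omega\bar\rho\,\mD_UP .
\]
Identity \eqref{mass} extends to Lipschitz $\varphi$ by mollification and dominated convergence. With $\varphi=P$ it reads
\[
\Big[\int_\Omega\rho P\Big]_0^t=\int_0^t\!\!\int_\Omega\rho\,\mD_UP+\rho\,(v-U)\cdot\gr P .
\]
We subtract and use \eqref{DP} to obtain
\begin{equation}\label{evolRT}
[E_{RT}]_0^t\le C\int_0^tE_{RT}\,dt'-\int_0^t\!\!\int_\Omega\rho\,(v-U)\cdot\gr P .
\end{equation}
The sum of \eqref{evolK} and \eqref{evolRT} is \eqref{evol}. In it the two terms of size $1/\e$, gravity and $\partial_zP$, appear only through $F$.
\end{proof}

\subsubsection{The energy inequality}
It remains to absorb the last term in \eqref{evol}. Since $\rho\le\chi+\rho_-$ and $F$ is bounded,
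\[
\Big|\int_\Omega\rho\,(v-U)\cdot F\Big|\le E_K+C\rho_-+\frac12\int_\Omega\chi|F|^2 .
\]
Where $d>0$, and also outside $L$, we have $\bar\chi=0$ and so $\chi=|\chi-\bar\chi|$. By \eqref{Psize}, $d^2\le2|P|$ everywhere and $1\le2|P|$ outside $L$. Lemma \ref{lemF} then gives the pointwise bound
\[
\chi|F|^2\le C(r^2+\e^8)\mathbf 1_L+C|\chi-\bar\chi|\,|P| .
\]
As $|L|\le C\e$, we conclude that $\int_\Omega\chi|F|^2\le C\e(r^2+\e^8)+CE_{RT}$. Dividing \eqref{evol} by $\e$, we arrive at
\[
\E(t)\le\E(0)+C\int_0^t\Big(\E(t')+r^2+\e^8+\frac{\rho_-+\nu}\e\Big)\,dt'
\]
for almost every $t$. The function $\E$ is essentially bounded, so Gronwall's lemma gives \eqref{EE}. \qed

\subsection{Proof of corollary \ref{corconv}}
Since $\chi_0=\bar\chi(0)$, we have $E_{RT}(0)=0$. The air contributes
\[
\tfrac12\rho_-\int_\Omega(1-\chi_0)|v_0-U(0)|^2\le C\rho_-
\]
to $E_K(0)$. Hence $\E(0)\le C\lambda^2$. In both cases $r\le C\e^{2j}$, so theorem \ref{teoEE} gives $\E(t)\le C(\e^{4j}+\lambda^2)$. Now \eqref{rate} follows from \eqref{c1} and \eqref{c2}. \qed

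\appendix
\section{Supporting material}

\subsection{Existence of finite energy flows}
Let $L^2_\sigma$ be the closure of $\V$ in $L^2(\Omega)$. It is the usual space of divergence-free fields with zero normal trace. The following construction is standard (see \cite[Chapter 2]{Lions}). We include it because of the boundary conditions and the inviscid case.

\begin{pro}\label{proexist}
Let $\chi_0$ be a characteristic function, $v_0\in L^2_\sigma$ and $e_0=0$. For every $T>0$ there is a finite energy flow on $[0,T]$ with these data. If $\rho_-,\nu>0$, it can be chosen so that
\[
\chi\in\{0,1\},\quad v\in L^2(0,T;H^1\cap L^2_\sigma),\quad \tau=2\nu\mathbb Sv,\quad \Sigma=0,\quad e=0 .
\]
\end{pro}

\begin{proof}
Choose linearly independent $w_1,w_2,\dots\in\V$ whose span is dense in $\V$ for the $C^1$ norm. We look for $v_k(t)$ in the span of $w_1,\dots,w_k$, with $v_k(0)\to v_0$ in $L^2$, such that
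\[
\int_\Omega\rho_k\big(\partial_tv_k+v_k\cdot\gr v_k+\e^{-1}e_z\big)\cdot w_i+2\nu\,\mathbb Sv_k:\mathbb Sw_i=0,\qquad i\le k .
\]
Here $\rho_k$ is transported by $v_k$, starting from $\chi_0+\max(\rho_-,1/k)(1-\chi_0)$. The mass matrix is uniformly positive for fixed $k$, and the coefficients depend continuously on the curve $v_k$. Schauder's theorem therefore gives a local solution. Testing with $v_k$ yields \eqref{ener} with equality, with $e=0$ and $\tau_k=2\nu\mathbb Sv_k$. So the solution is global.

Put $m_k=\rho_kv_k$. Along a subsequence, $\rho_k\rightharpoonup\rho$ weakly-$*$ in $L^\infty$, $m_k\rightharpoonup m_\infty$ weakly-$*$ in $L^\infty_tL^2$, and $\tau_k\rightharpoonup\tau$ in $L^2$. Also $\rho_kv_k\otimes v_k\rightharpoonup\Theta$ weakly-$*$ in the space of bounded families of measures on $\overline\Omega$. By the equations and the Arzel\`a--Ascoli theorem, the functions $\int\rho_k\varphi$, for $\varphi\in C^1(\overline\Omega)$, and $\int m_k\cdot w_i$ converge uniformly in time.

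For $c\in\R$ and $\xi\in\R^{n+1}$ we have $\rho_k(v_k\cdot\xi)^2\ge2c\,m_k\cdot\xi-c^2\rho_k$. We pass to the limit and optimize over rational $c$. This shows that $m_\infty=\rho v$ for some $v$, and that $\Sigma:=\Theta-\rho v\otimes v$ is positive semidefinite. Set $e(t)=\frac12\tr\Sigma_t(\overline\Omega)$. The total variation of $\Sigma_t$ is then at most $2e(t)$.

Identity \eqref{mass} passes to the limit. So does \eqref{mom} for $w=\sum c_i(t)w_i$, and hence for all admissible $w$ by density. Inequality \eqref{ener} follows by lower semicontinuity, after integration against nonnegative functions of time.

Now let $\rho_-,\nu>0$. By Korn's inequality $v_k$ is bounded in $L^2_tH^1$. The densities converge strongly in $C([0,T];(H^1)')$. Hence $v_k\rightharpoonup v$ in $L^2_tH^1$, and $\tau=2\nu\mathbb Sv$. The projections of $m_k$ on $L^2_\sigma$ converge weakly, uniformly in time, and so strongly in $L^2(0,T;(H^1\cap L^2_\sigma)')$. Consequently $\iint\rho_k|v_k|^2\to\iint\rho|v|^2$, which means that $\Sigma=0$.

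Finally, $\chi$ is a bounded solution of the transport equation for a divergence-free field in $L^2_tH^1$ tangent to $\partial\Omega$. Such solutions are renormalized \cite{DL}, \cite[Chapter VI]{BF}. Thus $\int_\Omega\chi(1-\chi)$ is constant in time, and it vanishes initially.
\end{proof}

\subsection{Potential initial data}

\begin{lem}\label{lempot}
Let $j\in\{1,2\}$. At $t=0$ take $\alpha_0=\nabla(u\cdot\nabla b)+\theta\nabla b$ and $\beta_0=-\frac12\nabla\theta$, enlarging $M$ if necessary. Suppose that for some $\psi\in C^1(\T^n)$
\[
\Big|u-\e^2\big(\tfrac12h\alpha_0+\tfrac13h^2\beta_0-(u\cdot\nabla b)\nabla b\big)-\nabla\psi\Big|\le M\e^{2j}\qquad\text{in }\{h(0,\cdot)>0\}.
\]
Then there is $v_0\in L^2_\sigma$ which is curl-free in the water and satisfies
\[
\frac1\e\int_\Omega\bar\chi(0)\,|v_0-U(0)|^2\le C\e^{4j}.
\]
\end{lem}

For $j=1$ the hypothesis only says that $u(0)$ is a gradient up to $O(\e^2)$.

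\begin{proof}
Let $\phi=\psi+\e^2\int_0^sW\,ds'$. In the water $\partial_z\phi=\e W=U_z$, and
\[
\widetilde\nabla\phi=\nabla\psi+\e^2\big(s\alpha_0+s^2\beta_0-(u\cdot\nabla b)\nabla b\big)+O(\e^4)=V+O(\e^{2j}).
\]
In the water, define $v_0$ as the $L^2$ projection of $U(0)$ on the closure of the gradients of functions in $C^1(\overline\Omega)$. Elsewhere set $v_0=U(0)$. Then $v_0-U(0)$ is orthogonal in $L^2(\Omega)$ to all gradients, so $v_0\in L^2_\sigma$. Its norm is at most that of $\gr\phi-U(0)$ in the water, whose volume is at most $C\e$.
\end{proof}

\subsection{Analytic profiles and sharpness of the rate}\label{secsharp}
Let $b$, $h_0$ and $u_0$ be real analytic on $\T^n$, with $h_0$ positive somewhere but otherwise of arbitrary sign. By the Cauchy--Kovalevskaya theorem, the equations in \eqref{SV} have an analytic solution $(h^0,u^0)$ on all of $[0,T]\times\T^n$, for some $T>0$. This is a profile with $r=O(\e^2)$. After decreasing $T$, the same theorem solves
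\[
\partial_th^1+\dv(h^0u^1+h^1u^0)=0,\qquad
\partial_tu^1+u^0\cdot\nabla u^1+u^1\cdot\nabla u^0+\nabla h^1=-\N[h^0,u^0]
\]
with zero data. Put $u=u^0+\e^2u^1$, and let $h$ solve \eqref{cont} with initial value $h_0$. Then $h-h^0-\e^2h^1$ solves a linear transport equation with a source of order $\e^4$, so it is $O(\e^4)$ in every $C^k$. Thus $(h,u)$ is a profile with $r=O(\e^4)$.

Now take $b=0$, $h_0=\cos x_1$, $u_0=0$ and $\alpha_0=\beta_0=0$. Consider any finite energy flow with $\chi_0=\mathbf 1_{\{s<h_0\}}$, $v_0=0$, $e_0=0$ and $\rho_-+\nu\le\e^9$. It satisfies the hypotheses of corollary \ref{corconv} for $(h^0,u^0)$, with $\lambda\le\e^4$. Theorem \ref{teoEE}, applied to $(h,u)$, and \eqref{c1} give
\[
H=h^0+\e^2h^1+O(\e^4)
\]
in $L^2$ on compact subsets of $\{h^0(t,\cdot)>0\}$. At $t=0$ we have $h^1=\partial_th^1=0$, $\gamma_0=0$ and $\gamma_1=\Delta h_0$. Hence
\[
\partial_t^2h^1=\dv(h_0\N)=\tfrac13\Delta(h_0^3\Delta h_0),
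\]
which equals $4/3$ at $x_1=0$. So $h^1$ does not vanish on the wet set for small $t>0$, and $|H-h^0_+|_{L^2}$ is of exact order $\e^2$ at such times.

\end{document}
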